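# Wolff's axioms at all scales imply the Kakeya estimate in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\delta$-tubes in $\mathbb R^n$ satisfying the linear Wolff axioms at every scale are essentially disjoint. This is the sticky Kakeya theorem with no hypothesis on directions; results of this type were known for $n\le4$. It is a special case of a projection theorem for an arbitrary polynomial family of linear maps. We deduce the sharp restricted projection bound for every such family and every Borel set whose Hausdorff and packing dimensions agree. We also deduce the sticky Kakeya conjecture for complex lines and for polynomial curves.

## 1. Introduction

### Previous workA family of $r$-tubes in $\mathbb R^n$ satisfies the *linear Wolff axioms with constant $A$* if every rectangular box $K$ contains at most $Ar^{1-n}|K|$ of the tubes. Hickman, Rogers and Zhang [HRZ, §9.3] discuss what survives of the Kakeya conjecture when separation of directions is replaced by such a condition. For $n\ge4$ the linear axioms at a single scale do not suffice, because of lines on quadrics. Guth and Zahl [GZ] conjectured that polynomial axioms do. Under those axioms, [HRZ] obtains dimension about $0.567n$.

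Another way to strengthen the hypothesis is to impose the linear axioms at every scale. This is the *sticky* case.

- Wang and Zahl settled it in $\mathbb R^3$ [WZ1, WZ2]. It is the main input to their proof of the three-dimensional Kakeya set conjecture [WZ3].
- Wang and Zakharov proved a sticky theorem under these axioms in $\mathbb R^4$ (see [LPSW, §1]). The paper [LPSW] treats planes of codimension two.
- For $n\ge5$, Kulkarni [K] obtained dimension $0.6037n+O(1)$ for sticky families with separated directions.

For separated directions, OpenAI preprints [O] prove the maximal conjecture in $\mathbb R^3$ and the set conjecture in $\mathbb R^4$. According to [K], a further OpenAI manuscript proves local smoothing, and hence the Kakeya conjecture, in all dimensions. I have not seen that manuscript, and nothing below uses it.

### Results

Fix linear maps $\pi_t:\mathbb R^D\to\mathbb R^m$ depending polynomially on $t\in\mathbb R^q$. For a subspace $S\subset\mathbb R^D$ put
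$$\operatorname{rk}S=\max_t\dim\pi_tS .$$
Let $Q_r$ be the cube $[-r,r]^d$ in the relevant dimension, and let $|E|_r$ be the number of dyadic $r$-cubes meeting $E$. An *$(S,\rho,r)$-plate* is a translate of $(S\cap Q_\rho)+Q_r$.

**Theorem 1.** *For $\theta\ge0$ and $\varepsilon>0$ there is $\eta>0$ such that the following holds for all small dyadic $\delta$. Suppose that $E\subset[0,1)^D$ satisfies*
$$|E\cap P|_r\le\delta^{-\eta}(\rho/r)^{\operatorname{rk}S+\theta}\tag{1}$$
*for all subspaces $S$, all dyadic $\delta\le r\le\rho\le1$ and all $(S,\rho,r)$-plates $P$. Then, for all $t\in[0,1)^q$ outside at most $\delta^{\eta-q}$ dyadic $\delta$-cubes,*
$$|\pi_tE'|_\delta\ge\delta^{\theta+\varepsilon}|E|_\delta\quad\text{whenever }E'\subset E\text{ and }|E'|_\delta\ge\delta^\eta|E|_\delta .$$

For $E\subset[0,1)^{2(n-1)}$, let $\mathbb T_r$ consist of the tubes $\{(t,x):0\le t<1,\ |x-a-tv|\le r\}$, where $(a,v)$ runs over the lower corners of the dyadic $r$-cubes meeting $E$.

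**Corollary 2.** *For $n\ge2$ and $\varepsilon>0$ there is $\eta>0$ such that the following holds for small dyadic $\delta$. Suppose that $\mathbb T_r$ satisfies the linear Wolff axioms with constant $\delta^{-\eta}$ for every dyadic $r\in[\delta,1]$. If measurable sets $Y(T)\subset T$, $T\in\mathbb T_\delta$, satisfy $\sum|Y(T)|\ge\delta^\eta\sum|T|$, then*
$$\Big|\bigcup_{T\in\mathbb T_\delta}Y(T)\Big|\ge\delta^\varepsilon\sum_{T\in\mathbb T_\delta}|T| .$$

**Corollary 3.** *Let $L\subset\mathbb R^D$ be Borel and let $\pi^*$ be a linear map with $\dim_PL=\dim_H\pi^*L=\alpha>0$. Put*
$$\beta=\min_S\big(\operatorname{rk}S+\max(0,\alpha-\dim\pi^*S)\big).$$

*(a) For almost every $t$, $\dim_H\pi_tL\ge\beta$.*

*(b) Suppose that, for each $g\in L$, a bounded set $K\subset\mathbb R^{q+m}$ contains $(t,\pi_tg)$ for a positive-measure set of $t$. Then $\dim_HK\ge q+\beta$.*

When $\pi^*$ is the identity, (a) is sharp for every family and every $\alpha$. Indeed, for a minimizing $S$, take a self-similar subset of $S$, or the product of a cube in $S$ with a self-similar set. Restricted projection theorems such as [GGW, CSWZ] allow all Borel sets but require special families. Here the family is arbitrary.

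When $\pi^*$ is a limit of scalar multiples of the $\pi_t$, we have $\dim\pi^*S\le\operatorname{rk}S$, so $\beta=\alpha$. Thus (b) gives full dimension for:

- sticky Kakeya sets of complex lines in $\mathbb C^n$;
- sticky families of polynomial curves of a given degree with every leading coefficient;
- sticky Kakeya sets in $\mathbb R^n$, which is Conjecture 1.1 of [WZ1].

The last statement would also follow from the manuscript described in [K]. I know no such deduction for the other two, for Theorem 1, or for Corollaries 2 and 3 in general. I do not prove the Guth–Zahl conjecture: the hypothesis at all scales is essential to the argument.

### Method

We show that an extremal counterexample is governed by an approximate group. We then show that if this group has small projections for a thin set of parameters, it has small projections along a whole curve. There a linearity test converts the group into subspaces.

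Extremal self-similar configurations come from [KLT, WZ1], and summing over scales follows [HS]. Comparing nearby projections to obtain additive structure is related to grains in [KLT] and to the argument of [Wu]. The linearity test is in the spirit of [BLR]. No sum-product theorem is used.

## 2. Approximate groups

We argue along a sequence of scales. Fix a nonprincipal ultrafilter on the indices $\nu$. Let $N=(N_\nu)$ be a sequence of powers of two tending to infinity. Every object may depend on $\nu$ unless called *fixed*. Statements hold for almost all $\nu$, and limits are taken along the ultrafilter. We use two principles freely.

- *Uniformity.* A bound $N^{o(1)}$ valid for every choice of a parameter from a given set holds uniformly on that set: choose a nearly worst parameter for each $\nu$.
- *Diagonalization.* If every finite subfamily of countably many conditions can be met, then all can be met at once.

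A *window* is a fixed nondegenerate interval $w=[a,b]\subset[0,1]$ with rational endpoints. Put $R_a=2^{\lfloor(1-a)\log_2N\rfloor}$ and $M_w=R_a/R_b=N^{|w|+o(1)}$.

Write $[N]=\{0,\dots,N-1\}$. Call $\mathcal G\subset[N]^D$ *Wolff* if $\mathcal G/N$ satisfies (1) with $\delta=1/N$ and $\eta=o(1)$. Subsets of Wolff sets are Wolff. A *$w$-piece* of $\mathcal G$ is a set
$$\{\lfloor(g-R_au)/R_b\rfloor:g\in\mathcal G,\ \lfloor g/R_a\rfloor=u\}\subset[M_w]^D.$$
It is Wolff with $M_w$ in place of $N$.

For nonempty $X$ put $\|X\|=\lim\log_N|X|_1$. Write $X\prec Y$ if $X$ is covered by $N^{o(1)}$ translates of $Y+Q_1$, and $X\sim Y$ if also $Y\prec X$. The relation $\prec$ is transitive. It is preserved by sums and by linear maps of norm at most $N^{o(1)}$.

A *group* is a set $A=-A$ containing $0$ with $A+A\prec A$. We write $2A,3A,\dots$ for iterated sumsets. For groups $A,B$ and a linear map $\Lambda$ of bounded norm, put
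$$A\wedge\Lambda^{-1}B=\{\xi\in2A+Q_2:\Lambda\xi\in2B+Q_2\}.$$
Write $A\wedge B$ when $\Lambda$ is the identity, and $A\wedge\ker\Lambda$ when $B=\{0\}$. Finally, put $A_w=R_b^{-1}(A\wedge Q_{R_a})$.

**Lemma 4.**

*(a) If $\|X+Y\|=\|Y\|$, then $X\prec Y-Y$. In particular, groups $A\prec A'$ with $\|A\|=\|A'\|$ satisfy $A\sim A'$.*

*(b) Let $K=A\wedge\Lambda^{-1}B$. Then $X\prec K$ if and only if $X\prec A$ and $\Lambda X\prec B$. In particular, $K$ is a group. Moreover,*
$$\|A\|-\|K\|=\|\Lambda A+B\|-\|B\|,$$
*and $A$ is covered by $N^{\|A\|-\|K\|+o(1)}$ translates of $K+Q_1$.*

*(c) If $X\prec A$ and $X\prec Q_{R_a}$, then $X/R_b\prec A_w$. If $w'=[a',b]\subset w$, $X\prec A_w$ and $X\prec Q_{M_{w'}}$, then $X\prec A_{w'}$.*

*(d) If windows $w_1,\dots,w_J$ partition $[0,1]$, then $\sum\|A_{w_i}\|=\|A\wedge Q_N\|$.*

*Proof.* (a) This is Ruzsa's covering argument. Take a maximal disjoint family of sets $x+Y+Q_1$ with $x\in X$, and compare volumes.

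(b) Suppose $X\prec A$ and $\Lambda X\prec B$. Cut $X$ into $N^{o(1)}$ parts, each in a translate of $A+Q_1$ and with image in a translate of $B+Q_1$. Differences within a part lie in $K$, so $X\prec K$. The converse is immediate.

Next take $B'=2B+Q_{O(1)}$ containing $\Lambda(K+Q_1)$, and a maximal $X\subset A$ with the sets $\Lambda x+B'$ disjoint. Comparing volumes gives $\#X=N^{\|\Lambda A+B\|-\|B\|+o(1)}$. The sets $x+K+Q_1$ are disjoint subsets of $3A+Q_3$. Also $\Lambda A\subset\Lambda X+2B'$, so $N^{o(1)}\#X$ translates of $K+Q_1$ cover $A$.

(c) The first claim follows from (b). For the second, cutting and translating reduces to $X\subset Y/R_b+Q_1$, where $Y\prec A$ has diameter $O(R_{a'})$. Apply the first claim to $Y$.

(d) By (c), the part of $A\wedge Q_N$ in any $R_a$-cube meets at most $N^{\|A_w\|+o(1)}$ cubes of side $R_b$. This bounds $\|A\wedge Q_N\|$ by the sum. Conversely, for $w_i=[a_i,b_i]$ choose a maximal $10JR_{b_i}$-separated subset of $A\wedge Q_{R_{a_i}}$, in the maximum norm. Sums of one point from each subset are $1$-separated and form a set $\prec A\wedge Q_N$. ∎

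Below, $J\ge2$ is a fixed integer and $\ell=1/J$. Constants in $O(\ell)$ depend only on $\pi$; other implied constants may depend on $J$.

Fix an integer $d>m\max(1,\deg\pi)$, and put
$$\gamma(s)=(s,s^d,\dots,s^{d^{q-1}}),\qquad p_s=\pi_{\gamma(s)}\qquad(2\le s\le3).$$
No nonzero polynomial of degree less than $d$ vanishes on $\gamma$. Applying this to minors gives $\operatorname{rk}S=\max_s\dim p_sS$.

Call a measurable set $T\subset[0,1]^q$ *$\ell$-dense* if it lies in a cube of side $N^{-\ell+o(1)}$ and has measure $N^{-q\ell-o(1)}$.

**Proposition A.** *Suppose Theorem 1 fails for $\varepsilon$. Then there are $N$ and $\kappa$ such that, for every $J$, there exist a group $U\subset Q_{O(N)}$, a Wolff set $\mathcal G^*\prec U$ and an $\ell$-dense set $T^*$ with*
$$\|\mathcal G^*\|\ge\kappa+\theta+\varepsilon,\qquad\|\pi_tU\|\le\kappa+O(\ell)\quad(t\in T^*).$$

**Proposition B.** *Let $U\subset Q_{O(N)}$ be a group with $\|\pi_tU\|\le\lambda$ on an $\ell$-dense set. Then $\|p_sU\|\le\lambda+O(\ell)$ for every $s\in[2,3]$.*

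**Proposition C.** *If $U\subset Q_{O(N)}$ is a group and $\mathcal G\prec U$ is Wolff, then $\|\mathcal G\|\le\theta+\sup_s\|p_sU\|$.*

Together these give $\varepsilon\le O(\ell)$ for every $J$, which proves Theorem 1.

## 3. Proof of Proposition A

### 3.1. Dimension of a point

We use a version of Hrushovski's coarse dimension [H].

*Finite objects* are built from rational numbers by forming finite tuples and finite sets. A *rule* is a map on finite objects that is first-order definable without parameters. There are countably many rules, and every explicit construction below is one. Choices are made by taking the first candidate in a fixed enumeration. Exponents in thresholds always have slack and are taken rational.

Say that $c$ *determines* $a$ if $a=\Phi(c)$ for a fixed rule $\Phi$. We tacitly include in $c$ both $N$ and a family with rational coefficients within $N^{-2}$ of those of $\pi$. In this section we use that family in place of $\pi$, which affects only bounded errors. Define
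$$\mathbf d(a\mid c)=\inf\{\lim\log_N\#X:\ a\in X,\ X\text{ is determined by }c\}.$$
Adding information to $c$ cannot increase this quantity.

**Lemma 5.** *For points of polynomial-size sets determined by $c$,*
$$\mathbf d(a,b\mid c)=\mathbf d(b\mid c)+\mathbf d(a\mid b,c).$$
*Also, for any $c$, every nonempty finite set $X$ contains a "generic" point $a$, meaning that $\mathbf d(a\mid c)\ge\lim\log_N\#X$.*

*Proof.* Suppose $b\in Y$, where $c$ determines $Y$, and $a\in\Phi(b,c)$, a set of size at most $N^\beta$. Then $(a,b)$ lies in
$$\{(a',b'):b'\in Y,\ a'\in\Phi(b',c),\ \#\Phi(b',c)\le N^\beta\}.$$
This gives "$\le$". Conversely, suppose $c$ determines $X\ni(a,b)$, and let $\beta<\mathbf d(a\mid b,c)$. Then $b$ is among the at most $N^{-\beta}\#X$ points whose fibre in $X$ has size at least $N^\beta$. This gives "$\ge$".

For the last claim, finitely many sets of smaller exponent cannot cover $X$. Diagonalize over the rules. ∎

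### 3.2. An extremal configuration

A *configuration* consists of a sequence $N$ and the following data:

- a nonempty Wolff set $\mathcal G\subset[N]^D$;
- a set $T\subset N^{-1}[N]^q$ with $\#T\ge N^{q-o(1)}$;
- for each $t\in T$, a subset $\mathcal G_t\subset\mathcal G$ with $\#\mathcal G_t\ge N^{-o(1)}\#\mathcal G$, a finite set $X_t\subset\mathbb Z^m$ and a finite group $B_t\subset\mathbb Z^m$, such that $\lfloor\pi_t\mathcal G_t\rfloor\subset X_t+B_t$.

It *realizes* $(\mu,\kappa)$ if, for all $t\in T$,
$$\|X_t\|+\|B_t\|\le\|\mathcal G\|-\mu,\qquad\|B_t\|\ge\kappa .$$
By diagonalization the realized pairs in $[0,\infty)^2$ form a compact set. Failure of Theorem 1 realizes $(\theta+\varepsilon,0)$, with $B_t=\{0\}$. Choose a realized pair with $\mu$ maximal, and then with $\kappa$ maximal. Let $c$ be a configuration realizing it.

Consider tuples $(g,t_1,\dots,t_{J+1})$ with $g\in\bigcap_j\mathcal G_{t_j}$ and all $t_j$ in one dyadic cube of side $R_\ell/N$. By Hölder's inequality, their number has the largest possible exponent, $\|\mathcal G\|+q+Jq(1-\ell)$. Choose such a tuple $(G,t_1,\dots,t_{J+1})$ generic over $c$, and put $e=(c,t_1,\dots,t_{J+1})$. The chain rule gives
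$$\mathbf d(G\mid e)=\|\mathcal G\|,\qquad\mathbf d(t_1\mid c,G)=q,\qquad\mathbf d(t_{j+1}\mid c,t_1,\dots,t_j)=q(1-\ell).\tag{2}$$

Let $w_i=[i\ell,(i+1)\ell]$, $r_i=R_{i\ell}$ and $M_i=r_i/r_{i+1}$. Put
$$G_i=\lfloor G/r_i\rfloor,\qquad\Gamma_i=G_{i+1}-M_iG_i,\qquad\tau_i=\lfloor M_it_1\rfloor/M_i,\qquad y_i=\lfloor\pi_{\tau_i}\Gamma_i\rfloor .$$
Set $h_i=\mathbf d(\Gamma_i\mid e,G_i)$ and $\lambda_i=h_i-\mu\ell$. By (2),
$$h_i=\mathbf d(\Gamma_i\mid c,G_i),\qquad\sum_{i<J}\lambda_i=\|\mathcal G\|-\mu,\qquad\mathbf d(\tau_i\mid c,G_i)=q\ell .$$
Call $e^*$ *admissible for $i$* if it determines $(e,G_i)$ and $\mathbf d(\Gamma_i\mid e^*)=h_i$.

A *$K$-approximate group* is a finite symmetric set $B\ni0$ such that $K$ translates of $B$ cover $B+B$.

**Lemma 6.** *Let $e^*$ be admissible for $i$.*

*(a) We have $\mathbf d(y_i\mid e^*)\ge\lambda_i$.*

*(b) Suppose that for each fixed $\sigma>0$, $e^*$ determines a family of at most $N^\sigma$ pairs $(X,B)$, one of which has $y_i\in X+B$. Suppose each $B$ is an $N^\sigma$-approximate group with $\#X\,\#B\le N^{\lambda_i+\sigma}$ and $\#B\ge N^{\beta-\sigma}$. Then $\beta\le\kappa\ell$.*

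*Proof.* Assume the hypothesis of (b) with an arbitrary $\lambda$ in place of $\lambda_i$. The pair $(c,G_i)$ determines a subset $\mathcal G'\ni\Gamma_i$ of a $w_i$-piece of $\mathcal G$ with $h_i\le\|\mathcal G'\|\le h_i+\sigma$.

The set of $g\in\mathcal G'$ with $\lfloor\pi_{\tau_i}g\rfloor\in\bigcup(X+B)$ is determined by $e^*$ and contains $\Gamma_i$. Hence one pair $(X,B)$ captures at least $N^{h_i-2\sigma}$ points of $\mathcal G'$.

The set of $\tau\in M_i^{-1}[M_i]^q$ for which some pair with these properties exists is determined by $(c,G_i)$ and contains $\tau_i$. It therefore has $M_i^{q-o(1)}$ elements.

Letting $\sigma\to0$ and diagonalizing, we realize $((h_i-\lambda)/\ell,\beta/\ell)$. Maximality of $\mu$ gives (a), using $B=\{0\}$. Maximality of $\kappa$ gives (b). ∎

### 3.3. Comparing two projections

Take $t\in\{t_1,\dots,t_{J+1}\}$, and put $x=\lfloor\pi_tG\rfloor$, $B=B_t$ and $A_i=B+Q_{r_i}$. Choose a maximal subset of $\lfloor\pi_t[N]^D\rfloor$ whose translates of $A_i$ are disjoint. Let $Z_i$ be its first element with $x\in Z_i+2A_i$. Thus $Z_i$ represents $x$ modulo $A_i$.

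Comparing volumes shows that $\mathbf d(Z_i\mid e,c')=0$ whenever $(e,c')$ determines a set $Y\prec A_i$ containing $x$. Consequently
$$\mathbf d(Z_0\mid e)=\mathbf d(Z_i\mid e,Z_{i+1})=\mathbf d(Z_i\mid e,G_i)=0,\qquad\mathbf d(Z_J\mid e)\le\|X_t\|.\tag{3}$$
Primes denote the same objects for a second parameter $t'$ from the list.

**Lemma 7.** *We have $\|B\|=\kappa$, $\mathbf d(Z_J\mid e)=\|\mathcal G\|-\mu-\kappa$ and $\mathbf d(Z_J'\mid e,Z_J)=0$.*

We need the asymmetric Balog–Szemerédi–Gowers theorem [TV, Theorem 2.35] in the following form.

> For fixed $C,\sigma>0$ there is $\sigma_0>0$ with this property. Suppose $A,P\subset\mathbb Z^m$ are finite, $\#A\le N^C$, and the equation $a+p=a'+p'$ has at least $N^{-6\sigma_0}\#A(\#P)^2$ solutions with $a,a'\in A$ and $p,p'\in P$. Then there are an $N^\sigma$-approximate group $H$ and a set $X$ with
> $$\#X\,\#H\le N^\sigma\#A,\qquad\#(A\cap(X+H))\ge N^{-\sigma}\#A,\qquad\#H\ge N^{-\sigma}\#P .$$

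*Proof of Lemma 7.* **Step 1: local coordinates.** Fix $i<J$. Choose $(\zeta,\zeta')\in\lfloor B_{w_i}\rfloor\times\lfloor B'_{w_i}\rfloor$ generic over $(e,G)$. By (3) and the chain rule,
$$e^*=(e,G_i,Z_i,Z_i',\zeta,\zeta')$$
is admissible. Since $|t-\tau_i|=O(1/M_i)$,
$$x=\pi_t(r_iG_i)+r_{i+1}y_i+O(r_{i+1}).$$
The same formula holds for $x'$ and $t'$, with the same $y_i$.

Choose $b_0\in2B$ with $\pi_t(r_iG_i)-Z_i-b_0=O(r_i)$, and put
$$u=y_i+\big\lfloor(\pi_t(r_iG_i)-Z_i-b_0)/r_{i+1}\big\rfloor+\zeta .$$
Then $e^*$ determines $u-y_i$. Also $|u|=O(M_i)$ and $x-Z_i-r_{i+1}u\in4B+Q_{O(r_{i+1})}$. By the volume comparison preceding (3), and by Lemma 4(c),
$$\mathbf d(Z_{i+1}\mid e,Z_i,u)=0,\qquad\mathbf d(u\mid e,Z_i,Z_{i+1})\le\|B_{w_i}\|.\tag{4}$$
Lemma 6(a) now gives
$$\lambda_i\le\mathbf d(u\mid e^*)\le\mathbf d(u\mid e,Z_i)\le\mathbf d(Z_{i+1}\mid e,Z_i)+\|B_{w_i}\|.$$
Summing over $i$, and using (3) and Lemma 4(d),
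$$\|\mathcal G\|-\mu\le\mathbf d(Z_J\mid e)+\sum_i\|B_{w_i}\|\le\|X_t\|+\|B\|\le\|\mathcal G\|-\mu .$$
So equality holds throughout:
$$\mathbf d(u\mid e^*)=\mathbf d(u\mid e,Z_i)=\lambda_i,\qquad\sum_i\|B_{w_i}\|=\|B\|,\qquad\mathbf d(Z_J\mid e)=\|\mathcal G\|-\mu-\|B\|.\tag{5}$$
The primed versions hold too.

**Step 2: the difference $u'-u$ has small dimension.** Put $b=u'-u$ and $c^*=(e,Z_i,Z_i')$. Since $e^*$ determines $b$, (5) gives
$$\mathbf d(u\mid c^*,b)=\mathbf d(u\mid c^*)=\mathbf d(u+b\mid c^*)=\lambda_i .$$
Let $\beta=\mathbf d(b\mid c^*)$. By the chain rule, $\mathbf d(b\mid c^*,u)=\beta$. We claim that $\beta\le\kappa\ell$.

Fix $\sigma$, and take $\sigma_0\le\sigma$ as in the quoted theorem. Then $c^*$ determines sets $W\ni u$ and $W'\ni u'$ of size at most $N^{\lambda_i+\sigma_0}$, and $P\ni b$ of size at most $N^{\beta+\sigma_0}$. The point $u$ lies in
$$W_1=\{a\in W:\#(P\cap(W'-a))\ge N^{\beta-\sigma_0}\}.$$
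By Cauchy–Schwarz, every $A\subset W_1$ with $\#A\ge N^{\lambda_i-\sigma_0}$ satisfies the hypothesis of the quoted theorem.

Apply it to $W_1$, remove $X+H$, and repeat until fewer than $N^{\lambda_i-\sigma_0}$ points remain. This takes at most $N^{3\sigma}$ steps. The remainder is determined by $c^*$, so it is too small to contain $u$. Translate all the sets $X$ by $y_i-u$. Since $\sigma$ was arbitrary, Lemma 6(b) proves the claim.

**Step 3: summation.** By Step 2, $\mathbf d(u,u'\mid c^*)\le\lambda_i+\kappa\ell$. On the other hand, $(e,G)$ determines $u-\zeta$, $u'-\zeta'$ and all the $Z_j,Z_j'$. So (4) gives
$$\mathbf d(u,u'\mid c^*)\ge\mathbf d(Z_{i+1},Z'_{i+1}\mid e,Z_i,Z_i')+\|B_{w_i}\|+\|B'_{w_i}\|.$$
Summing over $i$ and using (5),
$$\mathbf d(Z_J,Z_J'\mid e)\le\mathbf d(Z_J\mid e)+\kappa-\|B'\|.$$
Since $\|B'\|\ge\kappa$, we get $\|B'\|=\kappa$ and $\mathbf d(Z'_J\mid e,Z_J)=0$. Symmetry and (5) give the rest. ∎

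### 3.4. The group

Let $Z^j$ denote $Z_J$ for the parameter $t_j$. By (2) and Lemma 7,
$$\mathbf d(G\mid e,Z^1,\dots,Z^{J+1})=\mu+\kappa .$$
Hence the set
$$\mathcal G^*=\{g\in\mathcal G:\lfloor\pi_{t_j}g\rfloor\in Z^j+2B_{t_j}+Q_2\text{ for all }j\}$$
has $\|\mathcal G^*\|\ge\mu+\kappa\ge\kappa+\theta+\varepsilon$.

Put $U_0=Q_N$ and $U_j=U_{j-1}\wedge\pi_{t_j}^{-1}B_{t_j}$. Then $\mathcal G^*\prec U_j$ for all $j$. For some $1\le j\le J$ we have $\|U_j\|-\|U_{j+1}\|\le D\ell$. Take $U=U_j$. Lemma 4(b) gives $\|\pi_{t_{j+1}}U\|\le\kappa+D\ell$.

Consider the grid points $t$ in the common dyadic cube for which $|\pi_t\lfloor U\rfloor|_1\le N^{\kappa+(D+1)\ell}$. This set is determined by $(c,t_1,\dots,t_j)$ and contains $t_{j+1}$. By (2) it has $N^{q(1-\ell)-o(1)}$ elements. Let $T^*$ be the union of the corresponding $1/N$-cubes. This proves Proposition A. ∎

## 4. Proof of Proposition B

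Let $T$ be the $\ell$-dense set and $t^*=\gamma(s)$. By polar coordinates about $t^*$, there is a unit vector $v$ such that
$$T'=\{u>0:t^*+v/u\in T\}$$
has density $N^{-o(1)}$ in an interval of length $N^{-\ell+o(1)}$. Here $u\asymp1$. The map $\Pi(u)=u^d\pi_{t^*+v/u}$ is a polynomial in $u$ of degree at most $d$, with bounded coefficients. Its coefficient of $u^d$ is $p_s$.

If a set $X$ has density $\beta$ in an interval $I$, averaging gives $h\ge\beta|I|/4$ such that $X\cap(X-h)$ has density at least $\beta^2/4$. Fix $j$ and apply this $j$ times. We obtain $u_0$ and $h_1,\dots,h_j=N^{-\ell+o(1)}$ with
$$u_\omega=u_0+\sum_{i\in\omega}h_i\in T'\qquad\text{for all }\omega\subset\{1,\dots,j\}.$$

Put $K_\omega=U\wedge\ker\Pi(u_\omega)$ and $K^*=U\wedge\ker p_s$. By Lemma 4(b), $\|K_\omega\|\ge\|U\|-\lambda$. We bound from above the number of tuples $(\xi_\omega)\in\prod K_\omega$, counted to unit accuracy.

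Polynomial division gives
$$\Pi(u)\xi_\omega=(u-u_\omega)f_\omega(u)+O(1).$$
Here $f_\omega$ is an $\mathbb R^m$-valued polynomial of degree at most $d-1$. Its coefficients are $O(N)$, and its coefficient of $u^{d-1}$ is $p_s\xi_\omega$.

Define $\hat\xi_A=\sum_{\omega\supset A}\xi_\omega$ and $\hat f_A=\sum_{\omega\supset A}f_\omega$. The $\hat\xi_A$ recover the $\xi_\omega$ by Möbius inversion. Coefficient by coefficient,
$$\Pi(u)\hat\xi_A=(u-u_A)\hat f_A(u)-\sum_{i\notin A}h_i\hat f_{A\cup\{i\}}(u)+O(1).\tag{6}$$

Reveal the pairs $(\hat f_A,\hat\xi_A)$ to unit accuracy, in order of increasing $|A|$. Once the levels below $r$ are known, (6) gives the sums $\sum_{i\notin A}h_i\hat f_{A\cup\{i\}}$ with $|A|=r-1$, up to $O(1)$.

After multiplying rows and columns by factors $N^{o(1)}$, the matrix of this system is $N^{-\ell}$ times the inclusion matrix of $(r-1)$-sets in $r$-sets. That matrix has full rank [G]. Its nullity is therefore
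$$n_r=\max\Big(0,\binom jr-\binom j{r-1}\Big),$$
with $n_0=1$. So the polynomials at level $r$ have at most $N^{md(n_r+\ell\binom jr)+o(1)}$ possible values.

Given $\hat f_A$, we know $p_s\hat\xi_A$. Since $\hat\xi_A$ lies in a fixed iterated sumset of $U+Q_1$, Lemma 4(b) leaves at most $N^{\|K^*\|+o(1)}$ possibilities for it. As $\sum_rn_r=\binom j{\lfloor j/2\rfloor}$, we conclude that
$$2^j(\|U\|-\lambda)\le2^j\|K^*\|+md\binom j{\lfloor j/2\rfloor}+2^jmd\,\ell .$$
Divide by $2^j$ and let $j\to\infty$. Then $\|p_sU\|=\|U\|-\|K^*\|\le\lambda+md\,\ell$. ∎

## 5. Proof of Proposition C

### Step 1: a second extremal problem

Consider a nonempty Wolff set $\mathcal G\subset[N]^D$ and a group $U$ with $\mathcal G\prec U\prec Q_N$. Replacing $U$ by $U\wedge Q_N$, we may assume $U\subset Q_{4N}$.

Let $s$ range over a finite dyadic grid in $[2,3)$ of spacing at most $1/N$. Choose subspaces $V_s\subset\mathbb R^m$, and put $B_s=p_sU+(V_s\cap Q_N)$. Write $\mathbb E\|B_s\|$ for the limit of the average of $\log_N|B_s|_1$ over the grid, and similarly for other averages.

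In this section, such data *realize* $(\mu,\kappa)$ if
$$\mathbb E\|B_s\|\le\|\mathcal G\|-\mu,\qquad\mathbb E\dim V_s\ge\kappa .$$
By diagonalization, we can choose data with $\mu$ maximal, and then with $\kappa$ maximal. Since $V_s=0$ is allowed, it suffices to prove $\mu\le\theta$.

Let $\mathcal G_w$ be the largest $w$-piece of $\mathcal G$. By Lemma 4(c),
$$\mathcal G_w\prec U_w,\qquad p_sU_w+(V_s\cap Q_{M_w})\prec(B_s)_w .$$
For any partition of $[0,1]$ into windows, maximality of $\mu$ and Lemma 4(d) give
$$\|\mathcal G\|-\mu\le\sum_w(\|\mathcal G_w\|-\mu|w|)\le\sum_w\mathbb E\|p_sU_w\|\le\sum_w\mathbb E\|(B_s)_w\|\le\|\mathcal G\|-\mu .$$
Equality holds throughout. So the data $(\mathcal G_w,U_w,V_s)$ realize $(\mu,\kappa)$ for every window. Also, for each fixed $\epsilon>0$, the set of $s$ with $|(B_s)_w|_1>N^\epsilon|p_sU_w|_1$ has limiting density zero.

Now consider the $s$ for which some subspace $V'\supsetneq V_s$ satisfies
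$$|p_sU_w+(V'\cap Q_{M_w})|_1\le N^\epsilon|p_sU_w|_1 .$$
Their limiting density tends to zero with $\epsilon$. Otherwise, replacing $V_s$ by $V'$ and diagonalizing would increase $\kappa$.

There are only countably many windows. Hence for each fixed $\sigma>0$ there is a set $\Omega$ of density at least $1-\sigma^2$ such that, for every $s\in\Omega$ and every window $w$:

- **(R1)** $(B_s)_w\sim p_sU_w$.
- **(R2)** Every segment $X\subset V_s^\perp$ with $X\prec(B_s)_w$ has length at most $N^{o(1)}$.

Here (R1) uses Lemma 4(a). For (R2), a longer segment would give $V'\supsetneq V_s$ with $V'\cap Q_{M_{w'}}\prec(B_s)_{w'}$ in a short window $w'=[a',b]$, by Lemma 4(c). We have excluded this.

### Step 2: a short interval

Fix $J$, and take $\sigma=2^{-J}/(1000J)$. Let $I$ be a dyadic interval of length $R_\ell/N$ in which $\Omega$ has density at least $1-\sigma$. Let $s_0\in\Omega\cap I$. Such points $s_0$ have density at least $1-2\sigma$. We will prove
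$$\|\mathcal G\|\le\|B_{s_0}\|+\theta+O(\ell).\tag{7}$$
Averaging in $s_0$ and letting $J\to\infty$ then gives $\mu\le\theta$.

For $s\in\Omega\cap I$ and $|w|=\ell$, (R1) gives
$$(B_s)_w\sim p_sU_w\sim p_{s_0}U_w\sim(B_{s_0})_w .\tag{8}$$
Put $V=V_{s_0}$ and $k=\dim V$. The projection of $V_s\cap Q_{M_w}$ to $V^\perp$ is $\prec(B_{s_0})_w$, so it has diameter at most $N^{o(1)}$ by (R2). The same holds with $s$ and $s_0$ exchanged. Thus $V_s$ is the graph of a linear map $c_s:V\to V^\perp$ of norm $o(1)$.

Write $p_s=(y_s,z_s)$ in the coordinates $V\oplus V^\perp$, and put
$$\Delta_s=z_s-c_sy_s,\qquad F=U\wedge\ker z_{s_0}.$$
By (R1), $p_{s_0}U\sim B_{s_0}$. Hence $\|z_{s_0}U\|=\|B_{s_0}\|-k$. Since $F\wedge\ker p_{s_0}\sim U\wedge\ker p_{s_0}$, Lemma 4(b) gives $\|p_{s_0}F\|=k$. By Lemma 4(a),
$$y_{s_0}F\sim V\cap Q_N .\tag{9}$$

Among symmetric convex sets $Q_1\subset C\subset Q_N$ with $F\prec C$, choose one with $\|C\|$ minimal; diagonalization shows that one exists. For a linear map $\Lambda$ put $|\Lambda|_C=\sup_{\xi\in C}|\Lambda\xi|$. Call $\Lambda$ *negligible* if $|\Lambda|_C\le N^{o(1)}$. For maps of bounded norm,
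$$\Lambda\text{ is negligible}\iff\|\Lambda F\|=0.\tag{10}$$
The forward implication follows from $F\prec C$. Conversely, if $\|\Lambda F\|=0$, then $F\prec C'=\{\xi\in C:|\Lambda\xi|\le O(1)\}$. Minimality gives $\|C'\|=\|C\|$. But $2C$ contains $\gtrsim|\Lambda|_C$ disjoint translates of $C'$. This proves (10). In particular, $\Delta_{s_0}$ is negligible.

### Step 3: every $\Delta_s$ with $s\in\Omega\cap I$ is negligible

We show by induction on $0\le i\le J$ that $|\Delta_s|_C\le N^{1-i\ell+o(1)}$. The case $i=0$ is trivial. Assume the bound for some $i<J$, and put
$$w=[i\ell,(i+1)\ell],\qquad R=R_{(i+1)\ell},\qquad H=(B_{s_0})_w,\qquad f(s)=\Delta_s/R .$$
We must show that $f(s)$ is negligible. We have $\Delta_sF\prec B_s$ and $\Delta_sF\prec Q_{R_{i\ell}}$. By Lemma 4(c) and (8),
$$f(s)F\prec H\qquad(s\in\Omega\cap I).\tag{11}$$
Since $H$ is a group, (11) also holds for any fixed signed sum of values of $f$.

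Let $h_0$ be a power of two in $[|I|/(20J),|I|/(10J)]$, and let $\nabla_h$ denote a difference with step $h$. Consider the following statement.

> **$(P_j)$** For all grid steps $h_1,\dots,h_{j-1}\in[0,h_0]$, any two values of $\nabla_{h_1}\cdots\nabla_{h_{j-1}}f$ differ by a negligible map.

Differences are taken only where all the points involved lie in $\Omega\cap I$. Since $f(s_0)$ is negligible, it suffices to prove $(P_1)$.

*Proof of $(P_J)$.* By (9), the convex set $y_{s_0}C$ contains a centred ball in $V$ of radius $N^{1-o(1)}$. Choose $\xi_1,\dots,\xi_k\in C$ mapping to an orthogonal basis of that length. Let $Y_s$ and $Z_s$ be the matrices with columns $y_s\xi_j$ and $z_s\xi_j$.

Throughout $I$ we have $|Y_s^{-1}|\le N^{-1+o(1)}$. So $\hat c_s=Z_sY_s^{-1}$ and its derivatives of every fixed order are at most $N^{o(1)}$. The induction hypothesis, applied to the $\xi_j$, shows that $e_s=\hat c_s-c_s$ has norm at most $N^{-i\ell+o(1)}$. Hence
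$$f(s)=R^{-1}(z_s-\hat c_sy_s)+R^{-1}e_sy_{s_0}+\text{a negligible map}.$$

Let $\nabla$ be a $J$-fold difference with all its points in $\Omega\cap I$. Since $|I|^J=N^{-1+o(1)}$, it makes the first term negligible. By (11) and (9),
$$R^{-1}(\nabla e)(V\cap Q_N)\prec H .$$
This set is convex and lies in $V^\perp$, so (R2) bounds its diameter by $N^{o(1)}$. Thus $\nabla f$ is negligible.

*Proof that $(P_{j+1})$ implies $(P_j)$.* Let $g=\nabla_{h_1}\cdots\nabla_{h_{j-1}}f$. Its domain is obtained from a grid interval of length at least $0.9|I|$ by removing points of total length at most $h_0/10$.

For each grid step $h\in[0,h_0]$, let $\phi(h)$ be one value of $g(s+h)-g(s)$. By $(P_{j+1})$, the choice matters only negligibly. If $h+h'\le h_0$, some $s$ has $s$, $s+h$ and $s+h+h'$ all in the domain. Hence, uniformly,
$$|\phi(h+h')-\phi(h)-\phi(h')|_C\le E=N^{o(1)}.$$

Put $\Lambda=\phi(h_0)$ and $\psi(h)=\phi(h)-(h/h_0)\Lambda$. Then $2\psi(h)$ is within $2E$ of $\psi(2h)$ if $2h\le h_0$, and within $2E$ of $\psi(2h-h_0)$ otherwise. Taking $h$ to maximize $|\psi|_C$ gives $|\psi|_C\le2E$.

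By (11), it follows that $u\Lambda F\prec H$ for each grid ratio $u=h/h_0$. These ratios have spacing at most $N^{\ell-1+o(1)}$, and $|\Lambda|_C\le N^{\ell+o(1)}$. So there is $K=N^{o(1)}$ such that, for every real $u\in[0,1]$, the set $u\Lambda F$ is covered by $K$ translates of $H+Q_1$.

Suppose $\|\Lambda F\|>0$. Choose $K+1$ points of $\Lambda F$ that are $N^\epsilon$-separated, for some fixed $\epsilon>0$. By pigeonholing, two of them, $a$ and $a'$, satisfy $u(a-a')\in2H+Q_2$ for a set of $u$ of outer measure at least $(K+1)^{-2}$. Lemma 4(a) shows that the whole segment $[0,a-a']$ is $\prec H$. This contradicts (R2).

Hence $\Lambda$ is negligible by (10), and so is every $\phi(h)$. Any two points in the domain of $g$ are joined within it by $O(J)$ steps of length at most $h_0$. This proves $(P_j)$ and completes both inductions.

### Step 4: counting

By John's theorem, $C$ is comparable to a box with orthogonal axes of lengths $N^{a_j+o(1)}$. Let $S_a$ be the span of the axes with $a_j\ge a$. By Step 3, for $s\in\Omega\cap I$ the map $p_s|_{S_a}$ is within $N^{-a+o(1)}$ of a map of rank at most $k$.

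On each Grassmannian define
$$\Psi(S)=\max_{2\le s\le3}\big|\textstyle\bigwedge^{k+1}(p_s|_S)\big| .$$
This function is continuous and semialgebraic, and it vanishes exactly when $\operatorname{rk}S\le k$. The minors are polynomials in $s$ of degree at most some $d'=d'(\pi)$. Lagrange interpolation from $\Omega\cap I$ gives $\Psi(S_a)\le N^{d'\ell-a+o(1)}$.

By the Łojasiewicz inequality [BCR, Corollary 2.6.7], there is $c=c(\pi)\in(0,1)$ such that, whenever $a\ge(d'+1)\ell$, the subspace $S_a$ is within $N^{-c\ell}$ of a subspace $S$ with $\operatorname{rk}S\le k$.

Divide the scales into ranges from $r=N^a$ to $\rho=N^{a+\ell'}$, with a fixed $\ell'<c\ell$, rounding to dyadic scales. Suppose $a\ge(d'+1)\ell$ and no $a_j$ lies in $[a,a+\ell']$. Then the intersection of any translate of $C$ with a $\rho$-cube is covered by $O(1)$ many $(S,\rho,r)$-plates. Since $\mathcal G$ is Wolff, its part in that intersection meets at most $N^{(k+\theta)\ell'+o(1)}$ cubes of side $r$.

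The remaining ranges have total length $O(\ell)$ in the exponent. Multiplying over all ranges gives
$$\|\mathcal G\cap(g+C)\|\le k+\theta+O(\ell)\qquad\text{for all }g.$$
By Lemma 4(b), $\mathcal G$ is covered by $N^{\|B_{s_0}\|-k+o(1)}$ translates of $F+Q_1$. Since $F\prec C$, this proves (7), and Proposition C. ∎

## 6. The corollaries

*Proof of Corollary 2.* Take $m=n-1$ and $\pi_t(a,v)=a+tv$. Given $S$, call $t$ *regular* if $\dim\pi_tS=\operatorname{rk}S$. Let $S_0$ be the span of the kernels $K_t=S\cap\ker\pi_t$ over regular $t$, and let $W$ be the space of $v$-components of $S_0$. Elements of $K_u$ have the form $(-uv,v)$, so $S_0\subset W\times W$.

Fix a regular $t$. The kernels vary continuously over regular parameters, so those with $u\ne t$ already span $S_0$. Since $\pi_t(-uv,v)=(t-u)v$, we get $\pi_tS_0=W$. As $K_t\subset S_0$,
$$\operatorname{rk}S=\dim W+\dim(S/S_0).$$

An $(S,\rho,r)$-plate is covered by $O((\rho/r)^{\dim(S/S_0)})$ many $(W\times W,\rho,r)$-plates. The $r$-tubes belonging to one of these lie in a box of volume $O(\rho^{\dim W}r^{m-\dim W})$. Thus (1) holds with $\theta=0$ and constant $O(\delta^{-\eta})$.

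For $t$ in a set of measure $\gtrsim\delta^\eta$, there are $\gtrsim\delta^\eta\#\mathbb T_\delta$ tubes for which the slice of $Y(T)$ at $t$ has measure $\gtrsim\delta^{m+\eta}$. If $\eta$ is small, Theorem 1 shows that for at least half of these $t$, the centres of these tubes' slices meet at least $\delta^{\varepsilon/2}\#\mathbb T_\delta$ cubes of side $\delta$. Integrating in $t$ gives $|\bigcup Y(T)|\gtrsim\delta^{\varepsilon/2+2\eta}\sum|T|$. ∎

*Proof of Corollary 3.* After an affine change of parameter, it suffices to treat $t\in[0,1)^q$. Put
$$\theta=\alpha-\beta=\max_S\big(\min(\alpha,\dim\pi^*S)-\operatorname{rk}S\big)\ge0 .$$
Fix $\varepsilon>0$, and take $\eta<\min(\varepsilon,\alpha)$ so small that Theorem 1 holds with $4\eta$.

Some bounded Borel subset of $L$ has upper box dimension below $\alpha+\eta$ and $\pi^*$-image of Hausdorff dimension above $\alpha-\eta$. Translating and dilating, we may assume it lies in $[0,1)^D$; this changes $K$ by a diffeomorphism. Frostman's lemma and measurable selection give a probability measure $\mathbb P$ on it whose $\pi^*$-image assigns mass $O(r^{\alpha-\eta})$ to every $r$-ball.

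For small dyadic $\delta$, let $E_\delta$ be the set of points whose dyadic cube of side $r$ has mass at least $\delta^{2\eta}r^\alpha$ for every dyadic $r\in[\delta,1]$. Its complement has mass $O(\delta^\eta)$. The $O(r)$-neighbourhood of an $(S,\rho,r)$-plate has mass
$$\lesssim\delta^{-\eta}r^\alpha(\rho/r)^{\min(\alpha,\dim\pi^*S)} .$$
So $E_\delta$ satisfies (1) with $4\eta$.

We have $|E_\delta|_\delta\lesssim\delta^{-\alpha-\eta}$, and every set of mass at least $\delta^{\eta/2}$ meets $E_\delta$ in at least $\delta^{-\alpha+2\eta}$ cubes. Hence, outside a set of $t$ of measure $\delta^{4\eta}$, Theorem 1 gives
$$\mathbb P(E')\ge\delta^{\eta/2}\quad\Longrightarrow\quad|\pi_tE'|_\delta\ge\delta^{-\beta+3\varepsilon}.\tag{12}$$

(a) By Borel–Cantelli, almost every $t$ satisfies (12) at all small scales. In any cover of $\pi_tL$ by sufficiently small dyadic cubes, the cubes of some one side $\delta$ capture mass at least $\delta^{\eta/2}$. So $\dim_H\pi_tL\ge\beta-3\varepsilon$.

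(b) We may assume $K$ is Borel. The pairs $(g,t)$ with $(t,\pi_tg)\in K$ have positive product measure. In any cover of $K$ by sufficiently small dyadic cubes, those of some one side $\delta$ capture product measure at least $3\delta^{\eta/2}$. Then (12) applies for $t$ in a set of measure at least $\delta^{\eta/2}$. So there are at least $\delta^{-q-\beta+4\varepsilon}$ such cubes.

In both cases let $\varepsilon\to0$. ∎

The line family in the definition of [WZ1] need not be Borel. To apply Corollary 3, enlarge it to a Borel set of the same packing dimension. Then intersect with the closed set of lines that meet the compact Kakeya set in a unit segment.
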